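# Limits of canonical measures on towers of non-Archimedean curves, and the growth of Faltings heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kazhdan's theorem for towers of finite étale covers of a curve over a non-Archimedean field. We show that the different is the only obstruction to the convergence of canonical measures, so the theorem holds in residue characteristic zero. Over $\mathbb C_p$ it fails for every curve of genus at least two. It nevertheless holds for the tower attached to any $\mathbb Z_p$-local system, and the geometric Sen operator determines the limit whenever it is nonzero. As an application, we find the asymptotic growth of the Faltings height in every such tower over $\overline{\mathbb Q}$.

## 1. Introduction

### 1.1. Background

Take a tower of finite Galois covers of a compact Riemann surface of genus $g\ge2$. Push the canonical measure of each cover down to the base and divide by the degree. Kazhdan [Ka] showed that these measures tend to a multiple of the hyperbolic measure when the tower converges to the universal cover. Baik, Shokrieh and Wu [BSW] proved convergence for an arbitrary limit cover. The limit measure depends only on that cover and has mass $g-1$.

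A curve $X$ over a complete algebraically closed non-Archimedean field $K$ also has a canonical measure, defined by Zhang [Zh], which lives on the Berkovich space $X^{\rm an}$. Shokrieh and Wu [SW] proved Kazhdan's theorem for metric graphs, and this accounts for the topological covers of $X^{\rm an}$. These are a small part of the étale covers: a curve with good reduction has no nontrivial ones. The extension to harmonic and tempered covers is raised in [SW, §1.3]. Here we treat arbitrary towers of finite étale Galois covers.

### 1.2. Our results

Let $X$ have genus $g\geq2$, and let $\{X_n\to X\}$ be a tower with degrees $d_n\to\infty$. Let $\nu_n$ be the pushforward of the canonical measure of $X_n$, divided by $d_n$. Let $D_n$ be the different of $X_n\to X$, regarded as a function on $X^{\rm an}$. Convergence of measures always means weak convergence.

**Theorem A. (A criterion)** *The measures $\nu_n$ converge if and only if the functions $D_n$ converge modulo constants. If $D_n$ is bounded at one point, the limit exists, has mass $g-1$, and depends only on the limit cover. This applies to every tower in residue characteristic zero. For the universal cover, the limit is then half the canonical divisor of the stable reduction.*

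The precise statement is Theorem 3.4. Now suppose that $K\supset\mathbb Q_p$, with $v(p)=1$. A $\mathbb Z_p$-local system $\mathbb L$ on $X$ has a geometric Sen operator $\theta$, which assigns to a point $z$ an element of $\operatorname{End}(\mathbb L_z)\otimes T_z^*X$. A linear form $\chi$ on the lattice $\operatorname{End}(\mathbb L_z)$ turns it into a cotangent vector $\chi(\theta)$. We write $d\chi$ for Haar probability measure on the $\mathbb Z_p$-valued linear forms.

**Theorem B. (A $p$-adic Kazhdan theorem)** *Let $X_n$ be the smallest cover trivializing $\mathbb L/p^n$. Then $\nu_n$ converges. If $\theta\not\equiv0$, then at every type 2 point*
$$D_n(x)=n+\frac1{p-1}-\int v_x(\chi(\theta))\,d\chi+o(1),$$
*and the limit of $\nu_n$ is half the curvature of the metric on $\Omega^1_X$ given by $\log\|\omega\|=\int\log|\omega/\chi(\theta)|\,d\chi$.*

See Theorems 4.2 and 5.1. For the tower defined by a class $\chi\in H^1(X,\mathbb Z_p)$ with Hodge–Tate differential $\omega_\chi\neq0$, the limit is $\frac12\operatorname{div}(\omega_\chi)$. Thus the genus of the stable reduction concentrates at the zeros of $\omega_\chi$.

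**Theorem C. (Failure for the universal cover)** *Let $K\supset\mathbb Q_p$. For every $X$, uncountably many different measures are limits of $\nu_n$ along cofinal towers, and along some cofinal towers there is no limit. The same holds for towers converging to the maximal abelian cover.*

See Theorem 5.3. Our last result is global. We write $h_F$ for the stable Faltings height of the Jacobian.

**Theorem D. (Growth of Faltings heights)** *Let $\pi\colon Z\to X$ be a smooth projective family over $\overline{\mathbb Q}$. Suppose that the Kodaira–Spencer Higgs field on its $i$-th cohomology is nonzero, and let $m_z$ be its order of vanishing at $z$. Let $X_n$ be the level $p^n$ cover defined by $R^i\pi_*\mathbb Z_p$ modulo torsion. Then*
$$h_F(X_n)\sim\frac{d_n\,n\log p}{12}\Big(4g-4-\sum_z\frac{m_z^2}{1+m_z}\Big).$$

Theorem 6.2 gives the formula for an arbitrary $\mathbb Z_p$-local system. For example, embed any curve in its Jacobian and let $X_n$ be its preimage under $[p^n]$. Then $h_F(X_n)\sim\frac13\,g(X_n)\log p^n$.

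### 1.3. Related work and directions

We use the different function of Cohen, Temkin and Trushin [CTT]. The integral formula in Lemma 3.1 is a form of Temkin's description of it by profile functions [Te]. Lepage [Le, §2.2] related the radius on which a $\mu_{p^n}$-torsor splits to its Hodge–Tate differential. Section 4 extends that idea to arbitrary local systems. Its model is Sen's theorem on $p$-adic Lie extensions [Se], whose Lie-theoretic consequences Ohkubo [Oh] extended to imperfect residue fields. The operator $\theta$ is due to Faltings, Pan and Rodríguez Camargo [Fa, Pa, RC]. We give an elementary construction of it, with the estimates that we need. The limit for the universal cover in Theorem A is the measure that Pille-Schneider [PS] obtains from degenerating hyperbolic metrics.

To our knowledge, the growth of Faltings heights in covers was known only for special families. Jorgenson and Kramer [JK] proved $h_F(X_0(N))\sim\frac g3\log N$ for squarefree $N$ prime to $6$, and lower order terms appear in [JKSS]. Wilms [Wi] treats the curves $y^2=x^n-1$. These covers are branched, so they are not special cases of Theorem D. We do not treat branched towers, and we do not determine the full set of limits in Theorem C.

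### 1.4. Structure of the paper

Section 2 fixes notation. Section 3 separates the canonical measure into a ramification term and a resistance term, and proves Theorem A. Section 4 computes the ramification of a local system. Section 5 proves Theorems B and C, and Section 6 proves Theorem D.

## 2. Notation and background

### 2.1. Skeleta

Throughout, $K$ is complete and algebraically closed for a nontrivial valuation $v$, and $X$ is a smooth connected projective curve of genus $g\ge2$. The *$p$-adic case* means $K\supset\mathbb Q_p$ with $v(p)=1$. Our references for Berkovich curves are [BPR, ABBR].

A semistable model gives a finite metric graph $\Gamma\subset X^{\rm an}$, its skeleton, and a retraction $\tau_\Gamma$ onto it. The annulus $a<v(t)<b$ has length $b-a$. The stable model gives the minimal skeleton $\Gamma_X$. A unique segment joins each point $x$ to $\Gamma_X$. Its length $a_X(x)$ is infinite exactly when $x\in X(K)$.

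On $\Gamma$, let $\Delta\varphi$ be $\varphi''dx$ plus, at each point, a Dirac mass weighted by the sum of the outgoing slopes. A *test function* is a function $\varphi\circ\tau_\Gamma$ with $\varphi$ continuous and piecewise affine, breaking only at type 2 points. Test functions are dense in $C(X^{\rm an})$. Their Laplacians are exactly the finitely supported measures of mass zero on type 2 points. For any function $w$ on type 2 points, $\Delta w$ denotes the linear form $\varphi\mapsto\int w\,\Delta\varphi$ on test functions.

Let $g(x)$ be the genus of a point, and put $\kappa_\Gamma=\sum_x(2g(x)-2+\operatorname{val}(x))\delta_x$. The measure $\kappa_X=\kappa_{\Gamma_X}$ is positive of mass $2g-2$. On $\Gamma$ we have
$$\kappa_\Gamma=\kappa_X+\Delta a_X.\tag{2.1}$$

For a nonzero rational $1$-form $\omega$ and $x\in\Gamma$, let $v_x(\omega)$ be its valuation relative to a local generator of the dualizing sheaf of the model. This is independent of the model. At the Gauss point of the subdisc $v(t)\ge s$ of an open unit disc, $v_x(dt)=s$. The function $v_\bullet(\omega)$ is continuous and piecewise affine on $\Gamma$, and the Poincaré–Lelong formula [KRZ, §2] reads
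$$\Delta v_\bullet(\omega)=\kappa_\Gamma-\tau_{\Gamma*}\operatorname{div}(\omega).\tag{2.2}$$

### 2.2. Canonical measures

For an edge $e$ of $\Gamma$, let $\ell(e)$ be its length and $R(e)$ the effective resistance between its endpoints in $\Gamma\setminus e$. The canonical measure is
$$\mu_X=\sum_xg(x)\delta_x+\sum_e\frac{dx|_e}{\ell(e)+R(e)}.$$
It has mass $g$ and does not depend on $\Gamma$. Let $r(\cdot,\cdot)$ denote effective resistance in $\Gamma$. Chinburg and Rumely [CR] proved that, for every $y\in\Gamma$,
$$\mu_X=\tfrac12\kappa_\Gamma-\tfrac12\Delta r(\cdot,y)+\delta_y.\tag{2.3}$$

### 2.3. Covers

A *cover* is a connected finite étale Galois cover $f\colon Y\to X$, with group $G$ and degree $d$. We put
$$\nu_Y=\tfrac1df_*\mu_Y,\qquad\bar\kappa_Y=\tfrac1df_*\kappa_Y.$$
An *infinite Galois cover* $X_\infty$ is given by a closed normal subgroup of infinite index in $\pi_1^{\text{ét}}(X)$. A tower *converges to* $X_\infty$ if $\bigcap_n\pi_1(X_n)$ is that subgroup. Each finite subcover of $X_\infty$ is then dominated by some $X_n$.

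The quotient of a semistable model by $G$ is semistable. Hence $f(\Gamma_Y)$ is a skeleton, and it contains $\Gamma_X$. For any skeleton $\Gamma\supset f(\Gamma_Y)$, the graph $\Gamma'=f^{-1}(\Gamma)$ is a skeleton of $Y$. The local degree $e_Y(x)$ is the order of the stabilizer of a point above $x$. The map $\Gamma'\to\Gamma$ stretches lengths by $e_Y$, and $\Delta(\varphi\circ f)=f^*\Delta\varphi$, where $f^*\delta_x=e_Y(x)\sum_{f(y)=x}\delta_y$. We regard $G$-invariant functions, such as $a_Y$, as functions on $X^{\rm an}$.

Extending $K$ changes none of these graphs, functions or measures. We may therefore assume, when convenient, that the residue field is uncountable.

A *generic disc* at a type 2 point $x$ is a component $B$ of $X^{\rm an}\setminus\{x\}$ which misses $f(\Gamma_Y)$ for every cover $Y$. There are countably many covers, so all but countably many components are generic. Each generic disc is an open unit disc, and its preimage in any cover is a disjoint union of open unit discs. For $z\in B(K)$, choose a coordinate $t$ with $t(z)=0$. Let $B(z,s)$ be the subdisc $v(t)\ge s$, and let $x_s$ be its Gauss point.

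## 3. Canonical measures and the different

### 3.1. The different

For $f(y)=x$, the *different* is $D_Y(x)=v_y(f^*\omega)-v_x(\omega)$. It does not depend on $y$ or $\omega$. Put
$$\Phi_Y=D_Y+a_X-a_Y.$$

**Lemma 3.1.** *Let $Y$ be a cover.*

*(a) For a generic disc at $x$ and $s\geq0$, with $x_0=x$,*
$$D_Y(x_s)=\int_s^\infty\big(1-1/e_Y(x_{\sigma})\big)\,d\sigma .$$
*In particular, $D_Y$ increases with $Y$.*

*(b) $0\le D_Y(x)\le v(e_Y(x))$. In the $p$-adic case, $e_Y\ge p^{D_Y}$.*

*(c) $\Phi_Y$ extends to a test function, $\bar\kappa_Y=\kappa_X+\Delta\Phi_Y$, and $D_Y$ is $2g$-Lipschitz.*

*(d) On $f(\Gamma_Y)\setminus\Gamma_X$, the slope of $D_Y$ away from $\Gamma_X$ is at most $-1$. Moreover, $\Phi_Y(x)$ is the infimum of $a_X+D_Y$ on the segment from $\Gamma_X$ to $x$.*

*Proof.* On a component of $f^{-1}(B)$, write $f$ as $t=F(w)=\sum_{i\ge1}F_iw^i$. Since $F'$ has no zeros, $v(F')=v(F_1)\le v(iF_i)$ for all $i$. The Gauss point of the disc $v(w)\geq s'$ maps to $x_s$, where $s=\min_i(v(F_i)+is')$, and $ds/ds'=e_Y(x_s)$. Thus $D_Y(x_s)=v(F_1)+s'-s$. This has derivative $1/e_Y(x_s)-1$ and vanishes for large $s$, which gives (a).

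If $F$ has degree $j$, then $v(F_j)=0$ and $j$ divides $e_Y(x)$. Hence $D_Y(x)=v(F_1)\le v(j)$, which gives (b).

Applying (2.2) to $\omega$ and $f^*\omega$ gives
$$\tfrac1df_*\kappa_{\Gamma'}=\kappa_\Gamma+\Delta D_Y.\tag{3.1}$$
Together with (2.1), this yields $\bar\kappa_Y=\kappa_X+\Delta\Phi_Y$. Both measures are positive of mass $2g-2$, so the slopes of $\Phi_Y$ are at most $2g-2$ in absolute value. The functions $a_X$ and $a_Y$ are $1$-Lipschitz, so $D_Y$ is $2g$-Lipschitz.

Off $\Gamma_X$, the slope of $\Phi_Y$ in a direction away from $\Gamma_X$ is minus the $\bar\kappa_Y$-mass of the branch in that direction. So $\Phi_Y$ is nonincreasing, and it is constant beyond $f(\Gamma_Y)$. Since $a_Y\geq0$, with equality on $f(\Gamma_Y)$, the remaining assertions follow. ∎

**Lemma 3.2.** *In the $p$-adic case, let $s_Y(z)$ be the infimum of the $s>0$ for which $Y$ splits over $B(z,s)$. Then*
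$$e_Y(x_s)\ge p^{(s_Y(z)-s)/2},\qquad D_Y(x)\le s_Y(z)\le D_Y(x)+3.$$

*Proof.* For $s<s_Y(z)$ we have $e_Y(x_s)\ge2$, so $D_Y(x_s)\ge(s_Y(z)-s)/2$. Lemma 3.1(b) gives the first inequality. Then $s_Y(z)-D_Y(x)=\int_0^{s_Y(z)}ds/e_Y(x_s)\le2/\log p<3$. ∎

### 3.2. The resistance term

Fix a type 2 point $o\in\Gamma_X$ and a point $o'$ above it. For $f(y)=x$, put $r_Y(x)=\frac1d\sum_{\gamma\in G}r(\gamma y,o')$. Pushing (2.3) forward and using (3.1), we obtain
$$\nu_Y=\tfrac12\big(\kappa_X+\Delta(a_X+D_Y-r_Y)\big)+\tfrac1d\delta_o.\tag{3.2}$$
The same formula holds for any type 2 base point $o$.

**Proposition 3.3.** *Let $Y$ run through the directed set of finite subcovers of an infinite Galois cover. For type 2 points $x_1\ne x_2$, the difference $r_Y(x_1)-r_Y(x_2)$ converges. The limit is zero if $e_Y(x_1)$ and $e_Y(x_2)$ are both unbounded.*

*Proof.* By (3.2), moving $o$ changes this difference by $O(1/d)$. We may therefore replace it by its average $S_Y$ over the two choices $o=x_1$ and $o=x_2$.

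Let $V_i=f^{-1}(x_i)$ and $V=V_1\sqcup V_2$, and give $a\in V$ the mass $e_a=e_Y(f(a))$. The energy of the harmonic extension to $\Gamma'$ of a function $\xi$ on $V$ has the form
$$Q(\xi)=\sum_{\{a,b\}}C_{ab}(\xi(a)-\xi(b))^2,\qquad C_{ab}\ge0.$$
Let $\xi_j$ be an orthonormal eigenbasis for $Q$ in $\ell^2(V,e)$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Put $w_{j,i}=\sum_{a\in V_i}e_a\xi_j(a)^2$. We have $r(a,b)=\sum_{j\ge1}(\xi_j(a)-\xi_j(b))^2/\lambda_j$. Averaging over $b\in V$ and $a\in V_i$ gives
$$S_Y=\frac1d\sum_{j\ge1}\frac{w_{j,1}-w_{j,2}}{\lambda_j}.$$

**Claim.** If $R$ is the resistance between $x_1$ and $x_2$ in $X^{\rm an}$, then $|w_{j,1}-w_{j,2}|\le2R\lambda_j$.

The harmonic extension of the indicator function of $V_1$ is pulled back from $X$. Therefore $\sum_{b\in V_2}C_{ab}=e_a/R$ for $a\in V_1$, and symmetrically for $V_2$. Multiply the eigenvalue equation at $a$ by $\xi_j(a)$ and sum over $V_i$. This gives
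$$Q_i(\xi_j)+\frac{w_{j,i}}R-\sum_{a\in V_1,\,b\in V_2}C_{ab}\xi_j(a)\xi_j(b)=\lambda_jw_{j,i},$$
where $Q_i$ is the part of $Q$ coming from pairs inside $V_i$. Subtract the two equations. Since $0\le Q_i(\xi_j)\le\lambda_j$ and $0\le w_{j,i}\le1$, the claim follows.

For $\varepsilon>0$, let $G_Y^\varepsilon(\cdot,a)$ be the solution on $\Gamma'$ of
$$-\Delta G+\varepsilon G\cdot f^*(\delta_{x_1}+\delta_{x_2})=\delta_a.$$
It is positive by the maximum principle. For $a\in V_i$, its diagonal value is
$$g^\varepsilon_{Y,i}=G_Y^\varepsilon(a,a)=\frac1d\sum_{j\ge0}\frac{w_{j,i}}{\lambda_j+\varepsilon}.$$
If $h\colon Y'\to Y$ is a further cover, then $G_Y^\varepsilon(h(\cdot),a)$ is the sum of the $G_{Y'}^\varepsilon(\cdot,a')$ over the points $a'$ above $a$, weighted by local degrees. Hence $g^\varepsilon_{Y,i}$ decreases with $Y$, and so it converges.

By the claim, for every $Y$ dominating a fixed $Y_0$,
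$$|S_Y-(g^\varepsilon_{Y,1}-g^\varepsilon_{Y,2})|\le2R\varepsilon(g^\varepsilon_{Y,1}+g^\varepsilon_{Y,2})\le2R\varepsilon(g^\varepsilon_{Y_0,1}+g^\varepsilon_{Y_0,2}).$$
As $\varepsilon\to0$, the right side tends to $2R/\deg(Y_0/X)$, which can be made arbitrarily small. Thus $S_Y$ is Cauchy.

Finally, integrating the equation for $G_Y^\varepsilon$ gives $\varepsilon e_Y(x_i)g^\varepsilon_{Y,i}\le1$. If both local degrees are unbounded, then $g^\varepsilon_{Y,i}\to0$ for each $\varepsilon$, and so $S_Y\to0$. ∎

We write $r_\infty$ for the limit of $r_Y$ modulo constants. It depends only on $X_\infty$.

### 3.3. A criterion for convergence

**Theorem 3.4.** *Let $\{X_n\}$ be a tower converging to $X_\infty$.*

*(a) The measures $\nu_n$ converge if and only if $D_n(x)-D_n(x')$ converges for all type 2 points $x,x'$. If $D_\infty$ denotes the limit modulo constants, then*
$$\lim\nu_n=\tfrac12\big(\kappa_X+\Delta(a_X+D_\infty-r_\infty)\big),$$
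*a positive measure of mass $g-1$.*

*(b) If $D_n$ is bounded at one point, then $\nu_n$ converges and the limit depends only on $X_\infty$. This is always the case in residue characteristic zero.*

*(c) In residue characteristic zero, the limit for the universal cover is $\kappa_X/2$.*

*Proof.* The $\nu_n$ are positive of mass $g-1+1/d_n$, so convergence can be checked on test functions. Part (a) follows from (3.2) and Proposition 3.3.

In (b), Lemma 3.1 shows that $D_n$ is bounded at every point and increases to the supremum of $D_Y$ over all finite subcovers of $X_\infty$. In residue characteristic zero, $D_Y=0$ by Lemma 3.1(b).

For (c), Lemma 3.1(d) gives $f(\Gamma_Y)=\Gamma_X$ and $a_Y=a_X$. Hence $r_Y=a_X+r_Y\circ\tau_{\Gamma_X}$. The fundamental group of $X$ is that of a graph of profinite groups on $\Gamma_X$, whose vertex and edge groups are the decomposition groups [Sa, ABBR]. It is the profinite completion of the decomposition of a closed surface along essential curves. By residual finiteness of surface groups, the decomposition groups are infinite. Proposition 3.3 now shows that $r_\infty$ is constant on $\Gamma_X$, so $a_X-r_\infty$ is constant. ∎

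## 4. Ramification of $p$-adic local systems

We are now in the $p$-adic case. Put $c=1/(p-1)$ and fix a compatible system of $p$-power roots of unity. Let $\mathbb L$ be a $\mathbb Z_p$-local system of rank $N$, and let $X_n$ be the smallest cover trivializing $\mathbb L/p^n$. The valuation of a matrix is the least valuation of its entries.

### 4.1. The derivative of a local system

Let $z$ be a $K$-point of an open unit disc in $X^{\rm an}$, with coordinate $t$ vanishing at $z$. Choose a basis of $\mathbb L_z$, and let $\rho$ be the monodromy representation. Let $s_k$ be the infimum of the $s>0$ for which $\mathbb L/p^k$ is constant on $B(z,s)$.

Take a rational $s\in(s_k,s_k+1]$. On $B(z,s)$ we have $\rho\equiv1+p^k\alpha\pmod{p^{2k}}$, where $\alpha$ is a homomorphism to $M_N(\mathbb Z/p^k)$. A closed disc has trivial Picard group. So the entries of $\alpha$ are the Kummer classes of units $u_{ij}$ with $u_{ij}(z)=1$, unique up to $p^k$-th powers.

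For $m\le k$, the system $\mathbb L/p^{k+m}$ is constant on a subdisc around $z$ exactly when every series $\exp(p^{-m}\log u_{ij})$ converges there. This holds if the Gauss valuation of each $\log u_{ij}$ there exceeds $m+c$.

For any unit $u$ on $B(z,s)$ with $u(z)=1$, the coefficients of $\log u=\sum b_jt^j$ satisfy
$$v(jb_j)+js>0.\tag{4.1}$$
Since $v(j)\le(j-1)c$, we deduce
$$s_{k+m}\le s_k+m+c\qquad(0\le m\le k).\tag{4.2}$$
Repeated doubling gives $s_n-n\le s_k-k+1+\log_2(n/k)$ for $n\ge k$. In particular, $s_k\le k+O(\log k)$.

Define $\theta_k=p^k(u_{ij}'(z))\in M_N(K)$. On the smaller of the two discs used at levels $k$ and $k+1$, the units of level $k$ are the $p$-th powers of those of level $k+1$, up to $p^k$-th powers. By (4.1),
$$v(\theta_k)\ge k-s_k-1,\qquad v(\theta_k-\theta_{k+1})\ge2k-s_{k+1}-1.$$
For $j\geq k$, we have $\log_2((j+1)/k)\le j+1-k$, so the doubling bound gives $2j-s_{j+1}-1\ge2k-s_k-4$. The left side tends to infinity with $j$. Hence $\theta_k$ converges to a matrix $\theta=\theta(z)$, and
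$$v(\theta-\theta_k)\ge2k-s_k-4,\qquad v(\theta)\ge k-s_k-3.\tag{4.3}$$

Using other units, on any disc $B(z,s)$ with $s_k<s\le k+O(\log k)$, changes $\theta_k$ by a matrix of valuation at least $k-O(\log k)$. So $\theta(z)\,dt\in\operatorname{End}(\mathbb L_z)\otimes T^*_zX$ depends only on the germ of $\mathbb L$ at $z$.

Below, $\chi$ is a Haar random element of $\operatorname{Hom}(M_N(\mathbb Z_p),\mathbb Z_p)$, and $e_n(s)$ is the order of the monodromy group of $\mathbb L/p^n$ on $B(z,s)$.

**Proposition 4.1.** *For each $\sigma\in\mathbb Q$ and all sufficiently large $n$,*
$$\frac1{e_n(n+\sigma)}=\operatorname{Prob}\{v(\chi(\theta))+\sigma>c\}.$$

*Proof.* Put $k=\lceil n/2\rceil$, $m=n-k$ and $s'=n+\sigma$, and choose $s$ and $u_{ij}$ at level $k$. Then $s'-s\ge n/2-O(\log n)$.

The monodromy group on $B(z,s')$ is the image of $\alpha$ in $M_N(\mathbb Z/p^m)$. The reciprocal of its order is the probability that $\chi$ kills it modulo $p^m$. This is the probability that $u_\chi=\prod u_{ij}^{\chi_{ij}}$ is a $p^m$-th power on $B(z,s')$.

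Write $\log u_\chi=p^{-k}\chi(\theta)t+E(t)$. On $B(z,s')$, the terms of $E$ of degree at least two have valuation at least $n-O(\log n)$, by (4.1). The linear term satisfies the same bound, by (4.3). For large $n$ this exceeds $m+c$, uniformly in $\chi$.

Hence $u_\chi$ is a $p^m$-th power exactly when $\exp(p^{-n}\chi(\theta)t)$ converges on $B(z,s')$. That happens exactly when $v(\chi(\theta))+\sigma>c$. ∎

### 4.2. Asymptotics of the different

**Theorem 4.2.** *Let $x$ be a type 2 point and $z$ a point of a generic disc at $x$.*

*(a) The sequence $D_n(x)-n$ converges in $[-\infty,\infty)$ to*
$$\psi(x)=c-\int v(\chi(\theta(z)))\,d\chi,$$
*and $-v(\theta(z))\le\psi(x)\le c-v(\theta(z))$.*

*(b) There is a constant $C$, depending only on $N$, such that for all $n$ and $x$,*
$$|D_n(x)-\max(0,n+\psi(x))|\le C.$$

The integral in (a) is the meaning of $\int v_x(\chi(\theta))\,d\chi$ in Theorem B.

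*Proof.* (a) If $\theta(z)=0$, Proposition 4.1 gives $s_n-n\to-\infty$, and Lemma 3.2 applies. Suppose that $\theta(z)\neq0$. By Lemma 3.1(a),
$$D_n(x)-n=\int_0^\infty\Big(1-\frac1{e_n(n+\sigma)}\Big)d\sigma-\int_{-n}^0\frac{d\sigma}{e_n(n+\sigma)}.$$
Put $W=c-v(\chi(\theta))$. By Proposition 4.1 and monotonicity in $\sigma$, we have $1/e_n(n+\sigma)\to\operatorname{Prob}\{W<\sigma\}$ for almost every $\sigma$.

For large $n$, the first integrand vanishes outside a fixed interval. The second is $O(p^{\sigma/2})$, by Lemma 3.2 and (4.3). By dominated convergence, the limit is the expectation of $W$.

For the inequalities, condition on all coordinates of $\chi$ except the one paired with a largest entry of $\theta$. This shows $\operatorname{Prob}\{v(\chi(\theta))>v(\theta)+j\}\le p^{-j-1}$ for integers $j\ge0$. The sum of these bounds is $c$.

(b) Put $w=-\psi(x)$. By Lemma 3.2, it suffices to estimate $s_n$. From (4.3) and (a) we get $s_n\ge\max(0,n-w-4)$. For the upper bound we first improve (4.2).

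**Claim.** Let $M_k=\min(s_k-k+w,\ k-4)$. If $\eta\in(0,1]$ is rational and $m\geq0$ satisfies $m+1<M_k-\log_2(1/\eta)$, then $s_{k+m}\le s_k+\eta$.

Choose $s$ and $u_{ij}$ at level $k$. Every $z'\in B(z,s)(K)$ has the same value of $s_k$ as $z$, and we may take $\theta_k(z')=p^k((u_{ij}'/u_{ij})(z'))$. By (a), $v(\theta(z'))\ge w$. Apply (4.3) at all these points and use the maximum principle. We find that $tu'_{ij}/u_{ij}$ has Gauss valuation at least $M_k$ on $B(z,s)$.

Since $v(j)\le j\eta+\log_2(1/\eta)$, the series $\log u_{ij}$ has valuation at least $M_k-\log_2(1/\eta)>m+c$ on $B(z,s+\eta)$. Letting $s$ decrease to $s_k$ proves the claim.

We have $s_{20}\le v(d_{20})+3\le20N^2+3$. Define $k_0=20$ and $k_{i+1}=\lfloor3k_i/2\rfloor$. As long as $k_i\le w/2$, we have $M_{k_i}=k_i-4$, and the claim gives $s_{k_{i+1}}\le s_{k_i}+1/k_i$. These increments are summable. If $w=\infty$, we conclude that $s_n=O(1)$, as required.

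Otherwise, let $k$ be the first $k_i$ exceeding $w/2$. Then $s_k=O(1)$ and $M_k\ge w-k-4$. The claim with $\eta=1$ gives $s_n\le s_k+1$ for $n<w-5$. Using (4.2), we get $s_n=O(1)$ for all $n\le n_0=\max(20,\lceil w\rceil)$.

For $n\ge n_0$, put $E_n=s_n-n+w$, so that $E_{n_0}\le s_{n_0}$. By (4.2), $E_{n+1}\le E_n+1$. If $E_n>2$, the claim with $m=\eta=1$ gives $E_{n+1}\le E_n$. Thus $E_n\le\max(s_{n_0},3)$ for all $n\ge n_0$. ∎

The $D_n$ are uniformly Lipschitz, so there are two cases. Either $\psi=-\infty$ everywhere, or $\psi$ is finite and Lipschitz on every skeleton. We write $\theta\equiv0$ in the first case and $\theta\not\equiv0$ in the second. When $\theta\equiv0$, part (b) shows that $D_n$ is bounded.

### 4.3. Comparison with Hodge–Tate theory

Let $B'\subset X^{\rm an}$ be a closed disc. Let $A$ be the ring of functions on its universal pro-finite-étale cover, completed for the supremum norm. Write $[u]\colon\pi_1(B')\to\mathbb Z_p$ for the Kummer character of a unit $u$. We use two known results.

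**(HT)** There is a bounded $K$-linear map $\operatorname{HT}$ from continuous cocycles $\pi_1(B')\to A$ to $\Omega^1(B')$. It kills coboundaries, is compatible with restriction, and sends $[u]$ to $du/u$. For $\chi\in H^1(X,\mathbb Z_p)$, the forms $\operatorname{HT}(\chi|_{B'})$ are the restrictions of a global form $\omega_\chi$. The $\omega_\chi$ span $H^0(X,\Omega^1_X)$. See [Sc2, Theorem 3.20, Proposition 3.23, Lemma 3.24] and [BMS, §8]. After rescaling to the unit disc, the bound is the same for all $B'$.

**(dR)** Let $\pi\colon Z\to X$ be smooth and projective, defined over a finite extension of $\mathbb Q_p$. Let $\mathbb L$ be $R^i\pi_*\mathbb Z_p$ modulo torsion. Let $\vartheta$ be the Higgs field, that is, the graded Gauss–Manin connection on the Hodge bundles. Every point of $X(\mathbb C_p)$ lies in a disc $B'$ with an invertible coordinate $T$ and a matrix $\Pi\in GL_N(A)$ such that
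$$\rho(\gamma)\,\gamma(\Pi)=\Pi\exp\big([T](\gamma)\,\Theta\big),\qquad\Theta=\pm\vartheta(T\partial_T).\tag{4.4}$$
This is the degree zero graded piece of the de Rham comparison [Sc1, Theorem 8.8], evaluated on the cover. See also [LZ, Theorem 2.1].

**Proposition 4.3.** *(a) Suppose that $\rho-1$ has first row $(0,\chi_1,\dots,\chi_h)$ and all other rows zero, where $\chi_i\in H^1(X,\mathbb Z_p)$. Then $\theta\,dt$ has first row $(0,\omega_{\chi_1},\dots,\omega_{\chi_h})$ and all other rows zero.*

*(b) If (4.4) holds and $\tilde z$ is the base point above $z\in B'(K)$, then*
$$\theta(z)\,dt=\Pi(\tilde z)\,\Theta(z)\,\Pi(\tilde z)^{-1}\,dT/T.$$

*Proof.* (a) On the disc used at level $k$, we have $\chi_i\equiv p^k[u_{1,i+1}]\pmod{p^{2k}}$. Applying HT shows that $(\omega_{\chi_i}/dt)(z)$ differs from the corresponding entry of $\theta_k$ by an element of valuation at least $2k-s_k-O(1)$. This tends to infinity.

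(b) Multiplying $\Pi$ by a constant matrix and conjugating $\Theta$, we may assume that $\Pi(\tilde z)=1$. By Proposition 4.1, we can fix $\sigma$ such that, for large $k$, we have $s_k+1\le k+\sigma$ and $[T]\equiv0\pmod{p^k}$ on $B(z,k+\sigma)$.

Restrict to this disc. As $k\to\infty$, we have $\Theta\to\Theta(z)$ uniformly. We also have $\Pi\to1$ uniformly, because $\Pi$ is a uniform limit of functions on finite covers, each of which splits near $z$. Expanding (4.4), we see that the cocycle
$$\gamma\longmapsto\gamma(\Pi)-\Pi+p^k\big([u_{ij}](\gamma)\big)-[T](\gamma)\,\Theta(z)$$
has supremum norm $o(|p|^k)$. The disc has radius $|p|^{k+\sigma}$, so applying HT gives $\theta_k-\Theta(z)(T'/T)(z)\to0$. ∎

Relations of the form (4.4) are how the geometric Sen operator is defined, which explains our name for $\theta$.

## 5. A $p$-adic Kazhdan theorem

### 5.1. Towers attached to local systems

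**Theorem 5.1.** *For every $\mathbb Z_p$-local system with infinite monodromy, $\nu_n$ converges. If $\theta\not\equiv0$, the limit is $\kappa_\infty/2$, where*
$$\kappa_\infty=\kappa_X+\Delta(a_X+\psi).$$

*Proof.* If $\theta\equiv0$, apply Theorem 3.4(b). Otherwise $D_n-n\to\psi$. Also $e_{X_n}\ge p^{D_n}\to\infty$, so $r_\infty$ is constant by Proposition 3.3. Now apply Theorem 3.4(a). ∎

The metric in Theorem B is given by $-\log_p\|\omega\|_x=v_x(\omega)+\psi(x)-c$. By (2.1) and (2.2), its curvature is $\kappa_\infty$. This completes the proof of Theorem B.

We record how $\psi$ detects atoms. Off $\Gamma_X$, the slope of $a_X+\psi$ in a direction away from $\Gamma_X$ is minus the $\kappa_\infty$-mass of the branch in that direction. So $\psi$ has slope at most $-1$. As $x$ tends to $z\in X(K)$ along the segment from $\Gamma_X$, these branches shrink to $z$, and
$$\psi(x)=-\big(1+\kappa_\infty(\{z\})+o(1)\big)\,a_X(x).\tag{5.1}$$

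**Proposition 5.2.** *(a) Let $\Lambda\subset H^1(X,\mathbb Z_p)$ be a submodule on which $\chi\mapsto\omega_\chi$ is not identically zero. Let $X_n$ be the smallest cover killing all $\chi\in\Lambda$ modulo $p^n$. Then $\theta\not\equiv0$ and*
$$\kappa_\infty=\int_\Lambda\operatorname{div}(\omega_\chi)\,d\chi.$$

*(b) In the situation of (dR), suppose that $\vartheta\ne0$. Then $\theta\not\equiv0$, and $\kappa_\infty(\{z\})=\operatorname{ord}_z\vartheta$ for every $z\in X(\mathbb C_p)$.*

*Proof.* (a) Apply Proposition 4.3(a) to a basis of $\Lambda$. Almost every $\omega_\chi$ is nonzero, and then has zeros in at most $2g-2$ generic discs at $x$. There are uncountably many generic discs, so one of them contains no zero of $\omega_\chi$ for almost every $\chi$. On that disc, $v((\omega_\chi/dt)(z))=v_x(\omega_\chi)$ almost surely. Thus $\psi(x)=c-\int_\Lambda v_x(\omega_\chi)\,d\chi$, and (2.2) gives the formula.

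(b) The matrices $\Pi^{\pm1}$ are bounded, and (4.4) persists after extending $K$. Use generic discs avoiding the zeros of the nonzero entries of $\vartheta$. Proposition 4.3(b) and Theorem 4.2(a) give $\psi(x)=-v_x(\vartheta)+O(1)$ on $B'$. Along the segment to $z$, we have $v_x(\vartheta)=(1+\operatorname{ord}_z\vartheta)\,a_X(x)+O(1)$. Compare with (5.1). ∎

### 5.2. Dependence on the tower

**Theorem 5.3.** *Let $\mathbb L$ have $\theta\not\equiv0$, and let $X_\infty$ be any infinite Galois cover trivializing $\mathbb L$. Then some tower converging to $X_\infty$ has limit measure $\kappa_\infty/2$.*

*If $X_\infty$ dominates the maximal abelian pro-$p$ cover, then uncountably many measures arise as limits, and some tower converging to $X_\infty$ has no limit.*

*Proof.* Let $Y$ be a cover of degree $d$, and let $YX_n$ be its compositum with $X_n$. Put $b=v(d)+3$. In a generic disc, $Y$ splits over $B(z,s)$ for $s>b$, by Lemma 3.2. For these $s$, the covers $YX_n$ and $X_n$ have the same local degree at $x_s$. Lemma 3.1 and Theorem 4.2(b) give
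$$0\le D_{YX_n}(x)-D_n(x)\le\frac b{e_n(b)}\le b\,p^{\,b-D_n(x)}\le C_Y\,p^{-n-\psi(x)},$$
where $C_Y$ is independent of $x$ and $n$.

Enumerate the finite subcovers of $X_\infty$ as $Z_1,Z_2,\dots$. Starting with $Y_0=X$, put $Y_j=Y_{j-1}Z_jX_{n_j}$. Choose $n_j\geq j$ so large that $C_{Y_{j-1}Z_j}\,p^{-n_j}<1/j$. This tower converges to $X_\infty$. We have $D_{Y_j}-n_j\to\psi$, and all local degrees are unbounded. By Theorem 3.4 and Proposition 3.3, $\nu_{Y_j}\to\kappa_\infty/2$.

Since $g\ge2$, (HT) provides classes $\chi_1,\chi_2$ whose differentials are linearly independent over $K$. For $a\in\mathbb Z_p$, the forms $\omega_{\chi_1}+a\omega_{\chi_2}$ have pairwise distinct divisors. By Proposition 5.2(a), half of each of these divisors is a limit. If the construction uses $\chi_1$ at odd steps and $\chi_2$ at even steps, the two subsequences have different limits. ∎

## 6. Faltings heights

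Now let $X$ be a curve over $\overline{\mathbb Q}$. For a prime $\ell$, give the set of embeddings $\iota\colon\overline{\mathbb Q}\to\mathbb C_\ell$ its Galois-invariant probability measure $d\iota$. We normalize $v(\ell)=1$ on $\mathbb C_\ell$. For a cover $Y$, let $L(Y_\iota)$ be the total length of the minimal skeleton of $Y_\iota$, and put
$$I(Y_\iota)=\int\Phi_{Y_\iota}\,d(\kappa_{X_\iota}+\bar\kappa_{Y_\iota}).$$
By Lemma 3.1(d),
$$0\le I(Y_\iota)\le(4g-4)\max D_{Y_\iota}\le(4g-4)\,v(d).\tag{6.1}$$

### 6.1. Heights of covers

**Proposition 6.1.** *For every cover $Y$ of degree $d$,*
$$\frac{12\,h_F(Y)}d=\sum_{\ell\mid d}\log\ell\int I(Y_\iota)\,d\iota+O\big(1+\#\{\ell:\ell\mid d\}\big),$$
*with a constant depending only on $X$.*

*Proof.* Let $\bar\omega_Y^2$ be the self-intersection of the dualizing sheaf of the stable model, with the hyperbolic metric at infinity, divided by the degree of the field of definition. The arithmetic Riemann–Roch theorem [De, Fr] gives
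$$12\,h_F(Y)=\bar\omega_Y^2+\sum_\ell\log\ell\int L(Y_\iota)\,d\iota+O\Big(g(Y)+\max_\sigma\big|\log{\det}'\Delta_{Y_\sigma}\big|\Big).$$
Here $\sigma$ runs over the complex embeddings, and $\det'\Delta_{Y_\sigma}$ is the regularized determinant of the hyperbolic Laplacian. We estimate the three terms in turn.

*The self-intersection.* We have $\Omega^1_Y=f^*\Omega^1_X$, and the hyperbolic metrics agree. At a finite place, the stable model of $X$ gives $\omega$ the valuation $v_x(\omega)-a_X(x)$. The stable model of $Y$ gives $f^*\omega$ the valuation $v_x(\omega)+D_Y(x)-a_Y(x)$. The two metrics therefore differ by $\Phi_Y$, and their curvatures are $f^*\kappa_X$ and $\kappa_Y$. Bilinearity of the arithmetic intersection pairing (see [CL]) gives
$$\bar\omega_Y^2=d\,\bar\omega_X^2+d\sum_\ell\log\ell\int I(Y_\iota)\,d\iota .$$
By (6.1), only the primes dividing $d$ contribute.

*The lengths.* The part of $\Gamma_Y$ above $\Gamma_X$ has length at most $d\,L(X_\iota)$. If $\ell\nmid d$, then $D_Y=0$, and by Lemma 3.1(d) there is no other part.

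In general, $\Gamma_Y$ has at most $3g(Y)-3$ edges. An element of $G$ preserving an edge fixes it or flips it, so $f$ is injective on each half of an edge. Outside $\Gamma_X$, the image of a half-edge consists of at most two segments on which $a_X$ is monotone.

On such a segment, $D_Y$ is monotone with slope at least $1$ in absolute value, and $e_Y\ge\ell^{D_Y}$. Its lift therefore has length at most $\int_0^\infty\ell^{-D}dD=1/\log\ell$. Thus
$$L(Y_\iota)\le d\,L(X_\iota)+12(g(Y)-1)/\log\ell .$$
The sum of the length terms is within the stated error.

*The determinant.* There are finitely many surfaces $X_\sigma$, and the injectivity radius of $Y_\sigma$ is at least that of $X_\sigma$. Let $\lambda_1\le\lambda_2\le\cdots$ be the positive eigenvalues of $Y_\sigma$. For $t\le1$, the heat trace is $a/t+b+O(dt)$ with $a,b=O(d)$. Hence $\sum_je^{-\lambda_j}=O(d)$ and
$$\big|\log{\det}'\Delta_{Y_\sigma}\big|\le O(d)+\sum_j\int_1^\infty e^{-\lambda_jt}\,\frac{dt}t\le O(d)+\sum_je^{-\lambda_j}\log(1+1/\lambda_j).$$
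This is $O(d)$ once we know that $\lambda_j\gg(j/d)^2$ for $1\le j\le d$.

To prove that bound, cover $X_\sigma$ by finitely many small balls. The intersection graph of their lifts is connected, has bounded degree, and has $O(d)$ vertices. Walk around a spanning tree, and cut the walk into $j$ pieces of length $O(d/j)$. Suppose that a function $F$ has mean zero on the first ball of each piece. Chaining the Poincaré inequality along the pieces gives $\int F^2\ll(d/j)^2\int|\nabla F|^2$. We imposed $j$ linear conditions, so the min–max principle gives the bound. ∎

### 6.2. Growth in towers

Let $\mathbb L$ be a $\mathbb Z_p$-local system on $X$ with infinite monodromy. For $\iota\colon\overline{\mathbb Q}\to\mathbb C_p$, put $H(\iota)=0$ if $\theta\equiv0$ on $X_\iota$. Otherwise put
$$H(\iota)=4g-4-\sum_{z\in X_\iota(\mathbb C_p)}\frac{m_z^2}{1+m_z},\qquad m_z=\kappa_\infty(\{z\}).$$
In the second case $H(\iota)>2g-2$, since $\sum m_z\le2g-2$.

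**Theorem 6.2.** *For the tower attached to $\mathbb L$,*
$$\lim_{n\to\infty}\frac{h_F(X_n)}{d_n\,n\log p}=\frac1{12}\int H(\iota)\,d\iota .$$

*Proof.* The ratio $d_n/d_1$ is a power of $p$. By (6.1), the primes $\ell\ne p$ contribute $O(1)$ in Proposition 6.1. At $p$, the functions $\iota\mapsto I(X_{n,\iota})/n$ are locally constant and uniformly bounded. It therefore suffices to prove that $I(X_{n,\iota})/n\to H(\iota)$ for each $\iota$.

If $\theta\equiv0$, this follows from (6.1) and Theorem 4.2(b). Suppose that $\theta\not\equiv0$, and write $\Phi_n=\Phi_{X_n}$ and $\bar\kappa_n=\bar\kappa_{X_n}$. On $\Gamma_X$ we have $\Phi_n=D_n=n+O(1)$, so
$$\int\Phi_n\,d\kappa_X=(2g-2)n+O(1).\tag{6.2}$$

Take $n$ so large that $\psi>-n$ on $\Gamma_X$. Let $\tau_n(x)$ be the point where $\psi=-n$ on the segment from $\Gamma_X$ to $x$, or $x$ itself if there is no such point. Put
$$\Psi_n=(n+a_X+\psi)\circ\tau_n .$$
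The function $a_X+\psi$ is nonincreasing along the segment. So $\Psi_n(x)$ is the infimum of $a_X+\max(0,n+\psi)$ on it. Lemma 3.1(d) and Theorem 4.2(b) then give
$$|\Phi_n-\Psi_n|\le C\quad\text{on }X^{\rm an}.\tag{6.3}$$

Let $\varphi$ be a test function that factors through $\Gamma$. Integration by parts on the subgraph $\{\psi\ge-n\}$ of $\Gamma$ gives
$$\int\Psi_n\,\Delta\varphi=\int\varphi\circ\tau_n\,d\kappa_\infty-\int\varphi\,d\kappa_X .$$
Take $\varphi=\Phi_n$, whose Laplacian is $\bar\kappa_n-\kappa_X$. Using (6.3) and $\Psi_n\circ\tau_n=\Psi_n$, we obtain
$$\int\Phi_n\,d\bar\kappa_n=\int\Psi_n\,d\kappa_\infty+O(1).$$

The functions $\Psi_n/n$ are uniformly bounded. They tend to $1$ at every point at finite distance from $\Gamma_X$. At $z\in X(\mathbb C_p)$ we have $\Psi_n(z)=a_X(\tau_n(z))$, so $\Psi_n(z)/n\to1/(1+m_z)$ by (5.1). Bounded convergence gives
$$\frac1n\int\Phi_n\,d\bar\kappa_n\longrightarrow2g-2-\sum_zm_z\Big(1-\frac1{1+m_z}\Big).$$
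Adding (6.2) completes the proof. ∎

*Proof of Theorem D.* By Proposition 5.2(b), for every $\iota$ the numbers $m_z$ are the orders of vanishing of the algebraic Higgs field. So $H(\iota)$ is the constant in the statement, and Theorem 6.2 applies. ∎

**Examples 6.3.**

(i) If the Kodaira–Spencer field vanishes nowhere, then $h_F(X_n)\sim\frac13g(X_n)\log p^n$. This applies to the universal abelian surface over a compact Shimura curve with fine level structure.

(ii) Let $X$ be arbitrary, and let $X_n$ be its preimage under $[p^n]$ in the Jacobian. Here $\Lambda=H^1(X,\mathbb Z_p)$. The $\omega_\chi$ span the canonical system, which has no base point. So for each $z$, almost every $\omega_\chi$ is nonzero at $z$. By Proposition 5.2(a), $\kappa_\infty$ has no atoms at classical points, and again $h_F(X_n)\sim\frac13g(X_n)\log p^n$.

(iii) Let $X_n$ be the $\mathbb Z_p$-tower defined by a class $\chi$. If $\omega_\chi\ne0$ at the place $\iota$, with zeros of orders $m_1,\dots,m_k$, then $\sum m_i=2g-2$ and
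$$\frac{H(\iota)}{12}=\frac1{12}\sum_i\frac{m_i(m_i+2)}{m_i+1}.$$
The same expression appears in the Eskin–Kontsevich–Zorich formula for sums of Lyapunov exponents [EKZ].

## References

[ABBR] O. Amini, M. Baker, E. Brugallé, J. Rabinoff, *Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta*, Res. Math. Sci. 2 (2015).

[BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral $p$-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).

[BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).

[BSW] H. Baik, F. Shokrieh, C. Wu, *Limits of canonical forms on towers of Riemann surfaces*, J. reine angew. Math. 764 (2020).

[CL] A. Chambert-Loir, *Mesures et équidistribution sur les espaces de Berkovich*, J. reine angew. Math. 595 (2006).

[CR] T. Chinburg, R. Rumely, *The capacity pairing*, J. reine angew. Math. 434 (1993).

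[CTT] A. Cohen, M. Temkin, D. Trushin, *Morphisms of Berkovich curves and the different function*, Adv. Math. 303 (2016).

[De] P. Deligne, *Le déterminant de la cohomologie*, Contemp. Math. 67 (1987).

[EKZ] A. Eskin, M. Kontsevich, A. Zorich, *Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichmüller geodesic flow*, Publ. Math. IHÉS 120 (2014).

[Fa] G. Faltings, *A $p$-adic Simpson correspondence*, Adv. Math. 198 (2005).

[Fr] G. Freixas i Montplet, *An arithmetic Riemann–Roch theorem for pointed stable curves*, Ann. Sci. ÉNS 42 (2009).

[JK] J. Jorgenson, J. Kramer, *Bounds on Faltings's delta function through covers*, Ann. of Math. 170 (2009).

[JKSS] J. Jorgenson, J. Kramer, L. Smajlović, P. Spilioti, *Arakelov invariants of modular curves in large genus*, arXiv:2612.22358.

[Ka] D. Kazhdan, *On arithmetic varieties*, in Lie groups and their representations, Halsted, 1975.

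[KRZ] E. Katz, J. Rabinoff, D. Zureick-Brown, *Uniform bounds for the number of rational points on curves of small Mordell–Weil rank*, Duke Math. J. 165 (2016).

[Le] E. Lepage, *Resolution of nonsingularities for Mumford curves*, Publ. RIMS 49 (2013).

[LZ] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for $p$-adic local systems*, Invent. Math. 207 (2017).

[Oh] S. Ohkubo, *On Lie algebras arising from $p$-adic representations in the imperfect residue field case*, arXiv:1307.8107.

[Pa] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).

[PS] L. Pille-Schneider, *Hybrid convergence of Kähler–Einstein measures*, Ann. Inst. Fourier 72 (2022).

[RC] J. E. Rodríguez Camargo, *Geometric Sen theory over rigid analytic spaces*, arXiv:2205.02016.

[Sa] M. Saïdi, *Revêtements modérés et groupe fondamental de graphe de groupes*, Compositio Math. 107 (1997).

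[Sc1] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

[Sc2] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012.

[Se] S. Sen, *Ramification in $p$-adic Lie extensions*, Invent. Math. 17 (1972).

[SW] F. Shokrieh, C. Wu, *Canonical measures on metric graphs and a Kazhdan's theorem*, Invent. Math. 215 (2019).

[Te] M. Temkin, *Metric uniformization of morphisms of Berkovich curves*, Adv. Math. 317 (2017).

[Wi] R. Wilms, *On the Faltings height of the curve $y^2=x^n-1$*, arXiv:2601.15271.

[Zh] S. Zhang, *Admissible pairing on a curve*, Invent. Math. 112 (1993).
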